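\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{Dihedral rigidity in hyperbolic 3-space via a step potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the dihedral rigidity theorem of Chai and Wang for tetrahedra and prisms in hyperbolic $3$-space. It uses a Dirac operator on all of $\R^3$ whose potential jumps across the planes of the faces. No boundary value problem is solved and no corner is smoothed. The proof applies to every convex polyhedron of the upper half space model.
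\end{abstract}

\keywords{Dihedral rigidity, hyperbolic space, polyhedron, scalar curvature, Dirac operator, Witten deformation.}
\subjclass{53C21, 53C24, 53C27.}

\maketitle

\section{Introduction}

Throughout, hyperbolic $3$-space is the half space $\R^3_+=\{x^1>0\}$ with the metric
\[
  b=(x^1)^{-2}\delta ,
\]
where $\delta$ is the Euclidean metric. Put $\xi=(1,0,0)$ and denote the Euclidean inner product by a dot. A Euclidean plane with unit normal $N$ is umbilic for $b$, with mean curvature $-2N\cdot\xi$ in the direction of $N$. Angles are the same for $b$ and for $\delta$.

Our conventions are as follows. Let $P\subset\R^3_+$ be a compact convex Euclidean polyhedron with nonempty interior. Its faces are $F_i$ and their outward Euclidean unit normals are $N_i$. Let $g=\langle\cdot,\cdot\rangle$ be a smooth metric on a neighbourhood of $P$. This covers every Riemannian polyhedron diffeomorphic to $P$, by pulling back its metric. We write $R_g$ for the scalar curvature, $\nu_i$ for the outward $g$-unit normal of $F_i$, and $H_i=\dv_{F_i}\nu_i$ for the mean curvature. Along an edge $F_i\cap F_j$, the dihedral angles of $g$ and of $b$ have cosines $-\langle\nu_i,\nu_j\rangle$ and $-N_i\cdot N_j$.

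Gromov \cite{Gro} conjectured that the metric of a convex Euclidean polyhedron, or of a parabolic cube in hyperbolic space, is rigid under lower bounds on scalar and mean curvature and upper bounds on dihedral angles. Li \cite{Li1,Li2} proved several cases with minimal and constant mean curvature surfaces. Chai and Wang \cite{CW} extended the conjecture to all $(P,b)$ as above. Using capillary surfaces, they proved it for tetrahedra and prisms with a base on a horosphere, under further conditions on the angles and the shape.

The spinor proofs solve a boundary value problem for a twisted Dirac operator. Wang, Xie and Yu \cite{WXY1,WXY2} do so on the polyhedron itself, by developing index theory for manifolds with corners, and Wang and Xie \cite{WX} treat a class of hyperbolic polyhedra in this way. Brendle \cite{Bre} and Brendle--Wang \cite{BW} instead round off the corners and estimate the error, assuming matching and acute angles respectively. Chai and Wan \cite{CWan1,CWan2} carried this method over to hyperbolic space, with restrictions on the angles. Recently Bi \cite{Bi} removed the restrictions from the smoothing method in the Euclidean case, in all dimensions. His is the shortest earlier proof of the Euclidean conjecture that we know.

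We prove the following.

\begin{theorem}\label{main}
Suppose that
\begin{enumerate}
\item $R_g\ge-6$ in $P$;
\item $H_i\ge-2N_i\cdot\xi$ on each face $F_i$;
\item along each edge, the dihedral angle of $g$ is at most that of $b$.
\end{enumerate}
Then there is an isometry from $(P,g)$ onto $(P',b)$, where $P'\subset\R^3_+$ is a convex Euclidean polyhedron, which takes each $F_i$ to a face with outward normal $N_i$. In particular, equality holds everywhere in {\rm(1)}, {\rm(2)} and {\rm(3)}.
\end{theorem}

\begin{remark}
Theorem \ref{main} contains both main results of \cite{CW}: the first assertion gives the rigidity in \cite[Theorem 1.6]{CW}, and the second gives the comparison in \cite[Theorem 1.4]{CW}. The horospherical base, the lower bound on the dihedral angles and the cylinder trapping condition of that paper are not needed. One cannot require $P'=P$, since all boxes with faces parallel to the coordinate planes have the same curvatures and angles.
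\end{remark}

The idea is to replace the boundary condition by a potential. Extend $g$ and the $\nu_i$ to $\R^3$, let $\chi_i$ be the characteristic function of the half space beyond $F_i$, and for large $\lambda$ put
\[
  \Phi=\lambda\sum_i\chi_iN_i,\qquad X=\lambda\sum_i\chi_i\nu_i .
\]
We add $\Phi$ to the Dirac operator and use $X$ to complete a square in the Lichnerowicz formula. The mean curvatures then appear at order $\lambda$, and the term of order $\lambda^2$ is
\[
  |\Phi|^2-|X|^2=\lambda^2\sum_{i,j}\chi_i\chi_j\big(N_i\cdot N_j-\langle\nu_i,\nu_j\rangle\big).
\]
Along the edges, its sign is given by (3). A tilt of the $N_i$, small on $P$, makes it nonnegative everywhere.

This simplifies the spinor proofs above in three ways. (I) The angle hypothesis enters through this one line of algebra, so there is no conical analysis, no approximating domain and no interpolation between normals. (II) The spinor is found by comparison with an operator on $\R^3$ whose kernel and cokernel are explicit, so no index theorem and no boundary regularity are used. (III) Errors outside $P$ are absorbed pointwise by taking $\lambda$ large. From the literature we need only the Lichnerowicz formula, the basic elliptic and Sobolev estimates, and the homotopy invariance of the index.

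Several ingredients are borrowed. Dirac operators with potentials go back to Callias \cite{Cal} and Witten \cite{Wit}, and were used for scalar and mean curvature comparison by Cecchini and Zeidler \cite{CZ}. That a large potential outside a domain imposes a boundary condition is known as the infinite mass limit; see \cite{ALMR}, and \cite{Pan} for convex domains. The condition that our spinor satisfies in the limit is that of \cite{WXY1,Bre}. Approximation by data with strict angle inequalities is used in \cite{WXY2}. Moving the normals toward the radial direction, with a logarithmic cutoff at the vertices, is taken from \cite{Bi}; we need the cutoff only at vertices where more than three faces meet. The Killing connection goes back to Min-Oo \cite{Min}, and its use for hyperbolic polyhedra to \cite{WX,CWan1,CWan2}. As far as we know, the use of the pair $\Phi$, $X$ to compare dihedral angles is new.

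In Section \ref{sec:existence} we introduce the operator, prove an integral formula and find a solution. In Section \ref{sec:comparison} we bring in hypotheses (1) and (2) and estimate the solution. In Section \ref{sec:rigidity} we pass to a limit and construct the isometry.

\section{The operator and existence}\label{sec:existence}

\subsection{The setting}

The hypotheses involve only $g$, $\xi$ and the $N_i$. We may therefore translate and dilate $P$, carrying $g$ along, so that
\[
  P=\{x\in\R^3: N_i\cdot x\le h_i\text{ for all }i\},\qquad h_i\ge1 .
\]
Let $S_i=\{N_i\cdot x\ge h_i\}$, with characteristic function $\chi_i$. Then $S_i\cap P=F_i$, and the $S_i$ cover $\R^3\setminus P$. Extend $g$ to a smooth metric on $\R^3$ equal to $\delta$ outside a compact set, and extend $\nu_i$ as the normalized $g$-gradient of $N_i\cdot x$. Then $\dv\nu_i=H_i$ on $F_i$, and $\nu_i\neq\nu_j$ at every point if $i\neq j$.

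Let $Y=x/\sqrt{1+|x|^2}$, viewed as a vector field. There is $c>0$ such that
\begin{equation}\label{outward}
  \langle\nu_i,Y\rangle>0\ \text{ on }S_i,\qquad
  \sum_i\chi_i\langle\nu_i,Y\rangle\ge c\ \text{ on }\R^3\setminus P .
\end{equation}
Indeed, $\langle\nu_i,Y\rangle$ is $N_i\cdot Y$ times a function bounded below by a positive constant. If $x\notin P$, the segment from $0$ to $x$ crosses some face $F_i$, and then $x\in S_i$ and $N_i\cdot x\ge\max(1,|x|/\operatorname{diam}P)$.

In dimension three, spinors can be written as functions $q$ with values in the quaternions $\mathbb H$, with inner product $\langle p,q\rangle=\operatorname{Re}(\bar pq)$. Identify the standard basis $\xi_1=\xi,\xi_2,\xi_3$ of $\R^3$ with the imaginary units. The fields $e_k=\sum_l(g^{-1/2})_{kl}\,\partial_l$ form a $g$-orthonormal frame, and we identify a tangent vector $v=\sum v^ke_k$ with $\sum v^k\xi_k$. Tangent vectors will multiply spinors from the left, and vectors of the model $\R^3$, such as $N_i$ and $\xi$, from the right. The two actions commute and are skew-adjoint, and unit vectors act by isometries.

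The spin connection and the Dirac operator are
\[
  \nabla_vq=dq(v)+\tfrac14\sum_{k,l}\langle\nabla_ve_k,e_l\rangle\,\xi_k\xi_l\,q,
  \qquad Dq=\sum_ke_k\nabla_{e_k}q .
\]
The connection is metric and satisfies the Leibniz rule for both actions. For smooth compactly supported $q$, the Lichnerowicz formula \cite[Chapter II, \S8]{LM} reads
\begin{equation}\label{lich}
  \|Dq\|^2=\|\nabla q\|^2+\tfrac14\int R_g|q|^2 .
\end{equation}
Here $\|\cdot\|$ is the $L^2$ norm on $(\R^3,g)$, and integrals with no domain are over $\R^3$.

\subsection{An integral formula}

Let $\lambda>0$, and let $n_i:S_i\to\mathbb S^2\subset\R^3$ be smooth maps, each constant outside a compact set. From now on
\[
  \Phi=\lambda\sum_i\chi_in_i,\qquad X=\lambda\sum_i\chi_i\nu_i .
\]
For a vector field $W$, we write $W\otimes q$ for the one-form $v\mapsto\langle W,v\rangle q$.

\begin{lemma}\label{formula}
Let $\eta\in\R^3$, and let $W$ be a smooth bounded vector field with bounded divergence. For every $q\in H^1(\R^3,\mathbb H)$,
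\begin{align*}
  \|Dq+q(\Phi+\eta)\|^2
  ={}&\|\nabla q+(X-W)\otimes q\|^2+\frac\lambda2\sum_i\int_{\partial S_i}|\nu_iq-qn_i|^2\\
  &+\int\Big(\tfrac14R_g+|\Phi+\eta|^2-|X-W|^2-\dv W\Big)|q|^2\\
  &+\lambda\sum_i\int_{S_i}\Big(|q|^2\dv\nu_i-\sum_k\langle e_kq,\,q\,dn_i(e_k)\rangle\Big).
\end{align*}
\end{lemma}

\begin{proof}
By density, we may assume that $q$ is smooth with compact support. For a smooth $\R^3$-valued function $n$, define a vector field $J$ by $\langle J,v\rangle=\langle vq,qn\rangle$. Since $\langle e_kq,(\nabla_{e_k}q)n\rangle=\langle qn,e_k\nabla_{e_k}q\rangle$, we have
\[
  \dv J=2\langle Dq,qn\rangle+\sum_k\langle e_kq,\,q\,dn(e_k)\rangle .
\]
Integrate this over $\R^3$ with $n=\eta$, and over $S_i$ with $n=n_i$. The outward normal of $S_i$ is $-\nu_i$, so with \eqref{lich} we get
\begin{align*}
  \|Dq+q(\Phi+\eta)\|^2={}&\|\nabla q\|^2+\int\big(\tfrac14R_g+|\Phi+\eta|^2\big)|q|^2\\
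  &-\lambda\sum_i\Big(\int_{S_i}\sum_k\langle e_kq,\,q\,dn_i(e_k)\rangle+\int_{\partial S_i}\langle\nu_iq,qn_i\rangle\Big).
\end{align*}
In the same way, integrating $\dv(|q|^2W)$ over $\R^3$ and $\dv(|q|^2\nu_i)$ over $S_i$ gives
\begin{align*}
  \|\nabla q+(X-W)\otimes q\|^2={}&\|\nabla q\|^2+\int\big(|X-W|^2+\dv W\big)|q|^2\\
  &-\lambda\sum_i\Big(\int_{S_i}|q|^2\dv\nu_i+\int_{\partial S_i}|q|^2\Big).
\end{align*}
Subtract, and use $|q|^2-\langle\nu_iq,qn_i\rangle=\frac12|\nu_iq-qn_i|^2$.
\end{proof}

\subsection{Existence}

\begin{lemma}\label{existence}
Suppose that $n_i=N_i$ outside a compact set. For all large $\lambda$, there is a nonzero $q\in H^1(\R^3,\mathbb H)$ with
\begin{equation}\label{dirac}
  Dq+q\big(\Phi+\tfrac32\xi\big)=0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $B:H^1\to L^2$ be the operator in \eqref{dirac}, and let $B_0$ be the same operator for $g=\delta$ and $n_i\equiv N_i$. Thus $B_0q=D_0q+qG$, where $D_0=\sum\xi_k\partial_k$ and $G$ is the Euclidean gradient of
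\[
  f=\lambda\sum_i\max(N_i\cdot x-h_i,0)+\tfrac32x^1 .
\]
For large $\lambda$, the real function $e^{-f}$ lies in $H^1$, and $B_0e^{-f}=0$.

The range of $B_0$ is dense. For if $q\in L^2$ is orthogonal to it, then $D_0q=qG\in L^2$, so $q\in H^1$ by the Fourier transform. Lemma \ref{formula} for the metric $\delta$, with $n_i=-N_i$ and $\eta=W=-\frac32\xi$, gives
\[
  0=\|dq+G\otimes q\|^2+\frac\lambda2\sum_i\int_{\partial S_i}|N_iq+qN_i|^2 .
\]
So $e^fq$ is a constant that anticommutes with every $N_i$, and hence with $\xi_1,\xi_2,\xi_3$. As $\xi_3=\xi_1\xi_2$, it also commutes with $\xi_3$, so $q=0$.

Next, Lemma \ref{formula} for $\delta$, with $n_i=N_i$, $\eta=\frac32\xi$ and $W=Y-\frac32\xi$, gives
\[
  \|B_0q\|^2\ge\int\big(2G\cdot Y-|Y|^2-\dv Y\big)|q|^2 .
\]
By \eqref{outward} for $\delta$, if $\lambda$ is large, then $\|B_0q\|\ge\|q\|$ whenever $q$ vanishes on $P$.

Now let $B_s=(1-s)B_0+sB$ for $0\le s\le1$. These operators are elliptic, because $(1-s)I+sg^{-1/2}$ is positive definite. They have smooth leading coefficients and bounded lower order coefficients, and they equal $B_0$ outside a compact set. Hence $\|q\|_{H^1}\le C(\|B_sq\|+\|q\|)$. Choose a smooth function $\zeta:\R^3\to[0,1]$ that vanishes near $P$ and wherever $B\neq B_0$, and equals $1$ outside a ball $K$. Since $\|\zeta q\|\le\|B_0(\zeta q)\|=\|B_s(\zeta q)\|$, we obtain
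\[
  \|q\|_{H^1}\le C\big(\|B_sq\|+\|q\|_{L^2(K)}\big).
\]
By Rellich's theorem, each $B_s$ has finite-dimensional kernel and closed range. The index is constant along a norm-continuous path of such operators \cite[Section 19.1]{Hor}. As $B_0$ is onto and has a nonzero kernel, $\operatorname{ind}B=\operatorname{ind}B_0\ge1$.
\end{proof}

\section{Dihedral comparison}\label{sec:comparison}

Define the Killing connection by
\[
  \tilde\nabla_vq=\nabla_vq-\tfrac12\,vq\xi .
\]
Expanding the square gives $|\tilde\nabla q|^2=|\nabla q|^2+\langle Dq,q\xi\rangle+\frac34|q|^2$. Therefore
\begin{equation}\label{killing}
  |\nabla q|^2=|\tilde\nabla q|^2+\tfrac34|q|^2\qquad\text{wherever }Dq=-\tfrac32q\xi .
\end{equation}
Hypothesis (3) says that $|N_i-N_j|\le|\nu_i-\nu_j|$ along each edge. The function $t$ below makes this inequality strict.

\begin{proposition}\label{estimate}
Assume {\rm(1)} and {\rm(2)}. Let $t$ be a smooth positive function on $P$ such that
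\begin{equation}\label{strict}
  |N_i-N_j|<(1+t)|\nu_i-\nu_j|\quad\text{on }F_i\cap F_j,\text{ for all }i\neq j .
\end{equation}
Then there is $q\in H^1(P,\mathbb H)$ with $\int_P|q|^2=1$ and
\begin{equation}\label{maineq}
  \int_P|\tilde\nabla q|^2+\sum_i\int_{F_i}|\nu_iq-qN_i|^2\le C\int_{\partial P}(t+|dt|)\,|q|^2 ,
\end{equation}
where $C$ depends only on $P$ and $g$.
\end{proposition}

\begin{proof}
\emph{Step 1: the angles.} Extend $t$ to a smooth nonnegative function with compact support. The inequality
\[
  |N_i-N_j|\le(1+t)|\nu_i-\nu_j|\quad\text{on }S_i\cap S_j
\]
holds near $P$ by \eqref{strict}, and outside a compact set because $\nu_i=N_i$ there. Since $\nu_i\neq\nu_j$ for $i\neq j$, we can make it hold everywhere by adding to $t$ a large bump function supported away from $P$.

On $S_i$ we have $|N_i+tx|\ge N_i\cdot(N_i+tx)\ge1+t$. Define
\[
  n_i=\frac{N_i+tx}{|N_i+tx|}\quad\text{on }S_i .
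\]
For nonzero $z,w\in\R^3$,
\begin{equation}\label{projection}
  |z-w|^2=(|z|-|w|)^2+|z||w|\,\Big|\frac z{|z|}-\frac w{|w|}\Big|^2 .
\end{equation}
Hence $|n_i-n_j|\le|N_i-N_j|/(1+t)\le|\nu_i-\nu_j|$ on $S_i\cap S_j$. It follows that, on all of $\R^3$,
\begin{equation}\label{angles}
  |\Phi|^2-|X|^2=\lambda^2\sum_{i,j}\chi_i\chi_j\big(n_i\cdot n_j-\langle\nu_i,\nu_j\rangle\big)\ge0 .
\end{equation}

\emph{Step 2: the mean curvatures.} Consider the bounded continuous function
\[
  m_i=\dv\nu_i+2n_i\cdot\xi-\sum_k|dn_i(e_k)|\quad\text{on }S_i .
\]
On $F_i$ we have $|n_i-N_i|\le Ct$ by \eqref{projection}, and $|dn_i|\le C(t+|dt|)$. So (2) gives $m_i\ge-C(t+|dt|)$ on $F_i$. Choose a smooth compactly supported $\psi\ge0$ equal to $C_1(t^2+|dt|^2)^{1/2}$ on $P$. By \eqref{outward}, for a constant $C_1$ depending only on $P$ and $g$,
\[
  m_i+2\psi\langle\nu_i,Y\rangle>0\quad\text{on }F_i .
\]
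By continuity, there are $c'>0$ and a bounded neighbourhood $U$ of $P$ such that the left side is at least $c'$ on $S_i\cap U$, for each $i$. Now add to $\psi$ a large multiple of a smooth nonnegative function that is $0$ on $P$ and $1$ outside $U$. By \eqref{outward} again, $W=\psi Y$ then satisfies
\begin{equation}\label{faces}
  \sum_i\chi_i\big(m_i+2\langle\nu_i,W\rangle\big)\ge c'\quad\text{on }\R^3\setminus P .
\end{equation}
Both $W$ and $\dv W$ are bounded, and none of these choices depends on $\lambda$.

\emph{Step 3: the estimate.} Take $\lambda\ge4$ large, and let $q$ be given by Lemma \ref{existence}. By \eqref{dirac}, $|Dq+q(\Phi+\xi)|^2=\frac14|q|^2$. Lemma \ref{formula} with $\eta=\xi$, together with \eqref{angles}, yields
\begin{equation}\label{applied}
  0\ge\int\Big(|\nabla q+(X-W)\otimes q|^2+V|q|^2\Big)+2\sum_i\int_{F_i}|\nu_iq-qn_i|^2 ,
\end{equation}
where
\[
  V=\tfrac14(R_g+3)-|W|^2-\dv W+\lambda\sum_i\chi_i\big(m_i+2\langle\nu_i,W\rangle\big).
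\]
By \eqref{faces}, $V\ge1$ outside $P$ once $\lambda$ is large. In the interior of $P$, all the $\chi_i$ vanish and $Dq=-\frac32q\xi$. There, by \eqref{killing}, the first integrand in \eqref{applied} equals
\[
  |\tilde\nabla q|^2+\tfrac14(R_g+6)|q|^2-\dv(|q|^2W).
\]
Using (1), the divergence theorem, and $|W|\le C(t+|dt|)$ on $P$, we conclude that
\[
  \int_{\R^3\setminus P}|q|^2+\int_P|\tilde\nabla q|^2+2\sum_i\int_{F_i}|\nu_iq-qn_i|^2
  \le C\int_{\partial P}(t+|dt|)\,|q|^2 .
\]
If $q$ vanished on $P$, this would force $q\equiv0$. So we may normalize $\int_P|q|^2=1$. Finally, $|n_i-N_i|^2\le2|n_i-N_i|\le Ct$ on $F_i$, so replacing $n_i$ by $N_i$ gives \eqref{maineq}.
\end{proof}

\section{Rigidity}\label{sec:rigidity}

We now assume (1), (2) and (3), and prove Theorem \ref{main}.

\subsection{A Killing spinor}

We first choose smooth positive functions $t_\varepsilon$ satisfying \eqref{strict} such that $t_\varepsilon+|dt_\varepsilon|\to0$ in $L^2(\partial P)$ as $\varepsilon\to0$.

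Suppose that exactly three faces meet at each vertex, as they do in the tetrahedra and prisms of \cite{CW}. Then two faces that meet do so along an edge, and by (3) we can take the constant $t_\varepsilon=\varepsilon$.

In other polyhedra, two faces may share only a vertex. Fix $T>0$ with $|N_i-N_j|<(1+T)|\nu_i-\nu_j|$ on $P$ for all $i\neq j$. With $L=2\operatorname{diam}P$ and $\rho=Le^{-T/\varepsilon}$, put
\[
  t_\varepsilon(x)=\varepsilon\sum_{p}\log\frac{L}{\sqrt{|x-p|^2+\rho^2}},
\]
where $p$ runs over the vertices. For small $\varepsilon$, each term is positive on $P$, and $t_\varepsilon\ge T$ at the vertices. With (3), this gives \eqref{strict}. Polar coordinates in each face show that $\int_{\partial P}t_\varepsilon^2\le C\varepsilon^2$ and $\int_{\partial P}|dt_\varepsilon|^2\le C\varepsilon^2\log(L/\rho)=CT\varepsilon$.

Let $q_\varepsilon$ be the spinor given by Proposition \ref{estimate} for $t=t_\varepsilon$. The trace map $H^1(P)\to L^4(\partial P)$ is bounded, so the right side of \eqref{maineq} is at most
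\[
  o(1)\,\|q_\varepsilon\|_{H^1(P)}^2\le o(1)\Big(1+\int_P|\tilde\nabla q_\varepsilon|^2\Big).
\]
Hence the left side tends to $0$, and $q_\varepsilon$ is bounded in $H^1(P)$. A subsequence converges in $L^2(P)$, and then also in $H^1(P)$, because $\tilde\nabla q_\varepsilon\to0$. The limit $q$ is nonzero and satisfies
\begin{equation}\label{limit}
  \nabla_vq=\tfrac12\,vq\xi\ \text{ in }P,\qquad \nu_iq=qN_i\ \text{ on }F_i .
\end{equation}
The first equation expresses $dq$ linearly in $q$, with smooth coefficients. So $q$ is smooth up to the boundary, and it vanishes nowhere by uniqueness for ordinary differential equations.

\subsection{Upper half space coordinates}

Define an orthonormal frame $E_1,E_2,E_3$ on $P$ by $E_kq=q\xi_k$. Differentiating this with \eqref{limit}, and using $vw+wv=-2\langle v,w\rangle$, we find
\[
  \nabla_vE_k=\tfrac12(vE_1E_k-E_kvE_1)=\langle v,E_k\rangle E_1-\delta_{1k}\,v .
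\]
Also $d|q|^2(v)=\langle vE_1q,q\rangle=-\langle v,E_1\rangle|q|^2$. So the positive function $y^1=|q|^{-2}$ has gradient $y^1E_1$. For $k=2,3$, the form
\[
  \langle\nabla_v(y^1E_k),w\rangle=y^1\big(\langle v,E_1\rangle\langle w,E_k\rangle+\langle v,E_k\rangle\langle w,E_1\rangle\big)
\]
is symmetric in $v$ and $w$. As $P$ is convex, $y^1E_k$ is the gradient of a function $y^k$. The map $y=(y^1,y^2,y^3):P\to\R^3_+$ therefore satisfies
\[
  g=(y^1)^{-2}\sum_k(dy^k)^2=y^*b .
\]
On $F_i$, the second equation in \eqref{limit} says that $\nu_i=\sum_k(N_i\cdot\xi_k)E_k$. So the gradient of $N_i\cdot y$ there is $y^1\nu_i$, and $dy(\nu_i)=y^1N_i$. Thus $y$ maps $F_i$ into a plane with normal $N_i$, and $N_i$ points outward. This already gives equality in (1), (2) and (3).

\subsection{The image is a convex polyhedron}

It remains to see that $y$ is injective with convex image. We use the classical argument that passes from local to global convexity.

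Near any $p\in P$, the map $y$ extends to a diffeomorphism onto a small Euclidean ball $O$ centred at $y(p)$. Let $Q\subset O$ be the image of the corresponding piece of $P$. The boundary of $Q$ in $O$ lies in finitely many planes through $y(p)$, so $Q$ is a union of some of the closed cones into which these planes cut $O$. Hence $Q$ agrees in $O$ with its own tangent cone at $y(p)$. This cone is the image under $dy_p$ of the tangent cone of $P$ at $p$, so $Q$ is convex.

By compactness, any two distinct points of $P$ are joined by a shortest path in $P$ for the metric $y^*\delta$. Locally, $y$ maps this path to a shortest path in a convex set $Q$. So it maps the whole path to a straight segment of positive length. Therefore $y$ is injective and $P'=y(P)$ is convex. The boundary of $P'$ is the union of the planar sets $y(F_i)$, so $P'$ is a polyhedron with faces $y(F_i)$ and outward normals $N_i$. This proves Theorem \ref{main}. \qed

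\end{document}
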